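\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dn}{dn}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\dbar}{\bar{\partial}}
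\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{(\roman{enumi})}
\title{Maximum Entropy States of Point Vortices on Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the mean field theory of Onsager, Joyce and Montgomery, the equilibria of a neutral gas of point vortices maximize entropy at fixed energy, and they solve the sinh-Gordon equation.
We determine these maximizers on every flat torus and at every energy.
Their spectral curves form a single isoperiodic family, parametrized by the Willmore energy, which consists of the Schottky doubles of a Hele-Shaw droplet growing on the torus.
The spectral genus is the number of points of order two in the droplet.
The maximizer is unique up to translation if this number is at most two, and otherwise the maximizers form a three-dimensional torus.
We deduce the equivalence of the canonical and microcanonical ensembles and the sharp constants in two Moser--Trudinger inequalities.
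On a rectangular torus the maximizer is a shear flow up to an explicit energy and a dipole above it.
On the square torus it is a dipole at every positive energy.
\end{abstract}

\section{Introduction}

Onsager proposed that the large vortices of two-dimensional turbulence are negative temperature equilibria of a gas of point vortices~\cite{Ons49}.
For equally many vortices of each sign, Joyce and Montgomery turned this into a variational problem: maximize the entropy of two densities at fixed energy~\cite{JM73}.
Its Euler--Lagrange equation is the sinh-Gordon equation, known in this context as the sinh-Poisson equation.
The flat torus is the usual domain for simulations, and decaying turbulence on it was observed to approach a solution of this equation~\cite{MMS92}.

The equation has many doubly periodic solutions, and a number of them are explicit~\cite{TCL87,GC04}.
The problem is to decide which of them maximize the entropy.
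The two main candidates are a shear flow, called the \emph{bar}, and a pair of opposite vortices, called the \emph{dipole}.
Their entropies have been compared numerically on the square torus~\cite{YMC03}, and by a bifurcation analysis at small energy on nearly square tori~\cite{BS09}.
The range of temperatures in which the free energy is bounded below was found by Ohtsuka and Suzuki~\cite{OS06}.
More is known for vortices of a single sign: on a torus the minimizers of the free energy depend on one variable~\cite{LL07,GM19}, and in planar domains the equivalence of ensembles depends on the domain~\cite{CLMP95}.
For two signs, to our knowledge, the maximizers have not been identified on any torus beyond the regime of small energy.

In this paper we solve the problem for all flat tori and all energies.
The doubly periodic solutions are classified by spectral curves~\cite{PS89,Hit90,Bob91}, and we take two ideas about these curves from Hasse, Ogilvie and Schmidt~\cite{HOS26}.
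The first is that the deformations of a spectral curve that fix its periods and the conformal type form a one-dimensional family, with the Willmore energy as a parameter.
In our setting the Willmore energy is a multiple of the inverse temperature.
We follow the family that starts at the constant solution, and we continue it through changes of genus by writing it as a Hele-Shaw flow.
A maximum principle then compares an arbitrary spectral curve with the member of this family that has the same Willmore energy.
This yields the minimum of the free energy and a formula for all minimizers (Theorem~\ref{thm:minimizers}).

The second idea is to reduce modulo $2$ the periods along cycles that are tied to the branch points.
In the final section these residues separate the phases of the gas and decide when the minimizer is unique up to translation (Theorem~\ref{thm:phases}).
We then show that the maximum entropy states are exactly the minimizers of the free energy (Theorem~\ref{thm:entropy}), and we locate the transition from bar to dipole on rectangular tori (Theorem~\ref{thm:rectangle}).

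Several other ingredients are adapted from earlier work.
That planar Hele-Shaw flow is a Whitham deformation of Schottky doubles is due to Krichever, Mineev-Weinstein, Wiegmann and Zabrodin~\cite{KMWZ04}.
We control the topology of the droplet by iterating its Schwarz reflection, as Lee and Makarov did for planar quadrature domains~\cite{LM16}; Bergweiler and Eremenko treated the Green function of a torus in a similar way~\cite{BE16}.
The functional in Lemma~\ref{lem:trace} is modeled on that of Donaldson~\cite{Don85}.
Our construction of solutions from Hardy spaces follows the model of Sodin and Yuditskii for Jacobi matrices~\cite{SY97}.

\subsection{The Mean Field Problem}
\label{sec:problem}

Let $T=\bbC/\Gamma$ be a flat torus, scaled to have area $\pi$.
We write $m$ for the area measure divided by $\pi$, and $\av{\cdot}$ for the mean over $T$.
We put $\partial=\partial/\partial z$ and $\ddc=\frac{1}{4\pi}\Delta\,\dd x\,\dd y$, so that $\ddc|z|^2=m$ and $\ddc\log|z|^2=\delta_0$.

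\begin{definition}
A \emph{state} is a pair $n=(n_+,n_-)$ of nonnegative functions on $T$ with $\av{n_\pm}=1$ and $\av{n_\pm\log n_\pm}<\infty$.
Its stream function $\psi\in H^1(T)$ solves $-\partial\dbar\psi=n_+-n_-$, and its \emph{energy} and \emph{entropy} are
\[
\calE(n)=\av{|\partial\psi|^2},
\qquad
\calS(n)=-\av{n_+\log n_+}-\av{n_-\log n_-}.
\]
A \emph{maximum entropy state} is one that maximizes $\calS$ among the states of the same energy.
\end{definition}

The corresponding problem in the canonical ensemble is to minimize the \emph{free energy}
\begin{equation}
\label{eq:F}
F_t(u)=\av{|\partial u|^2}-t\log\bigl(\av{e^{2u}}\av{e^{-2u}}\bigr),
\qquad u\in H^1(T)/\bbR .
\end{equation}
Here $t>0$, and $-t$ is the inverse temperature in suitable units.
The parameter customary for mean field equations is $8\pi t$.
By~\cite{OS06}, $F_t$ is bounded below if and only if $t\le1$.
For $t<1$ the functional $F_t=(1-t)\av{|\partial u|^2}+tF_1$ is therefore coercive.
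Since $u\mapsto\av{e^{\pm2u}}$ is weakly continuous, $F_t$ has minimizers, and they are smooth.
By coercivity and elliptic estimates, minimizers for parameters $t_j\to t\in(0,1)$ have a subsequence that converges smoothly to a minimizer of $F_t$.

We normalize a critical point $u$ of $F_t$ by adding a constant so that $\av{e^{2u}}=\av{e^{-2u}}$, and we call this number $Z$.
Then $u$ solves
\begin{equation}
\label{eq:sinh}
\partial\dbar u+\varepsilon^2\bigl(e^{2u}-e^{-2u}\bigr)=0,
\qquad t=\varepsilon^2Z,
\end{equation}
with $\varepsilon>0$.
Conversely, every solution on $T$ of this equation is a normalized critical point of $F_t$ for $t=\varepsilon^2\av{e^{2u}}$.
The metric $4\varepsilon^2e^{2u}|\dd z|^2$ is that of a surface of mean curvature one, and the Willmore energy of a fundamental domain is $4\pi t$.

\subsection{The Spectral Curve of a Critical Point}
\label{sec:curve}

The material of this subsection is standard~\cite{Hit90}.
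We include proofs because the constants matter.
Let $u$ solve~\eqref{eq:sinh}, and let $\lambda=\zeta^2\in\bbC^\times$.
Equation~\eqref{eq:sinh} is the compatibility condition $\dbar L-\partial N+[L,N]=0$ of the system
\begin{equation}
\label{eq:lax}
\partial\eta=L\eta,\quad \dbar\eta=N\eta,
\qquad
L=(\partial u)J-\zeta^{-1}B^\ast,\quad N=-(\dbar u)J+\zeta B,
\end{equation}
for $\eta=(\eta_0,\eta_1)$, where
\[
J=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\qquad
B=\varepsilon\begin{pmatrix}0&e^{u}\\e^{-u}&0\end{pmatrix}.
\]
Changing the sign of $\zeta$ conjugates the system by $\diag(1,-1)$, and the system for $\xi=(\eta_0,\zeta\eta_1)$ depends only on $\lambda$.
For $|\lambda|=1$ we have $L+N^\ast=0$, so the system is unitary.

A \emph{Bloch solution} is a nonzero solution with $\eta(z+\gamma)=e^{a\bar\gamma+b\gamma}\eta(z)$ for all $\gamma\in\Gamma$.
Since $T$ has area $\pi$, the exponents $(a,b)\in\bbC^2$ are determined up to adding $(\gamma,-\bar\gamma)$ with $\gamma\in\Gamma$.
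Thus $a\in T$ and $h=b+\bar a\in\bbC$ are well defined, and the multiplier is unitary exactly when $h=0$.

\begin{lemma}
\label{lem:asymptotics}
Put $R=\varepsilon Z$, so that $R^2=tZ$.
For small $\zeta\neq0$ there is a Bloch solution $\eta=e^{a\bar z+bz}(e^{-u/2}p_0,e^{u/2}p_1)$, where $a$, $\zeta b$ and $p\in C^1(T,\bbC^2)$ are holomorphic at $\zeta=0$, and
\[
a=R\zeta+O(\zeta^2),\qquad b=-\varepsilon\zeta^{-1}+O(1),\qquad p=(1,1)+O(\zeta).
\]
\end{lemma}
\begin{proof}
In terms of $p$, the system reads
\begin{equation}
\label{eq:p}
\dbar p+ap=\zeta\varepsilon\,(e^{2u}p_1,e^{-2u}p_0),
\qquad
\partial p+bp=(\partial u)(p_0,-p_1)-\varepsilon\zeta^{-1}(p_1,p_0).
\end{equation}
In the first equation put $a=\zeta r$ and $p=(1,y)+\zeta\tilde p$, with constants $r,y$ and with $\tilde p\in C^{1,1/2}$ of mean zero, and divide by $\zeta$.
At $\zeta=0$ the mean of the equation is $r(1,y)=R(y,1)$, which has the nondegenerate solution $r=R$, $y=1$.
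The rest of the equation determines $\tilde p$, since $\dbar$ is invertible on functions of mean zero.
The implicit function theorem now gives $a$ and $p$.

We obtain a solution of $\dbar\eta=N\eta$ with multiplier $e^{a(\zeta)\bar\gamma}$.
The symmetry $\zeta\mapsto-\zeta$ gives a second one, pointwise independent of the first.
The operator $\partial-L$ commutes with $\dbar-N$, so it maps the first solution to a combination of the two with entire coefficients.
The first coefficient is periodic, hence a constant $-b$.
The second is a section of a flat line bundle on $T$ that is holomorphically nontrivial, because $a(\zeta)-a(-\zeta)\notin\Gamma$, and so it vanishes.
This proves the second equation of~\eqref{eq:p}, which gives the expansion of $b$.
\end{proof}

Fix $\gamma_0\in\Gamma\setminus\{0\}$.
Let $\Sigma^\circ\to\bbC^\times$ be the Riemann surface of the eigenvalues of the monodromy along $\gamma_0$, as a two-valued function of $\lambda$.
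The eigenlines of the system for $\xi$ form a holomorphic line bundle on $\Sigma^\circ$, and they consist of Bloch solutions because the monodromies commute.
So we have a holomorphic map $a:\Sigma^\circ\to T$ and a function $h$ with $h-\bar a$ locally holomorphic.
The monodromies have determinant one, so $a$ and $h$ are odd under the exchange of sheets $\sigma$.
By Lemma~\ref{lem:asymptotics} we may add a single point $o$ over $\lambda=0$, with local coordinate $\zeta$.
There are no branch points over $\bbS^1$, since the trace of the monodromy lies in $[-2,2]$ there.

\begin{definition}
The \emph{half curve} $X_u$ is the part of $\Sigma^\circ\cup\{o\}$ over the closed unit disc.
It is a compact connected Riemann surface with boundary, and $h=0$ on its boundary.
\end{definition}

The fundamental matrix of~\eqref{eq:lax} at $\bar\zeta^{-1}$ is the inverse adjoint of the one at $\zeta$.
Hence $\Sigma^\circ$ has a reflection in $\partial X_u$ that acts by $(a,b)\mapsto(-\bar b,-\bar a)$.
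The spectral curve is the Schottky double of $X_u$.

\begin{lemma}
\label{lem:boundary}
The restriction of $a$ to $\partial X_u$ is injective outside a finite set.
\end{lemma}
\begin{proof}
The multiplier defines a holomorphic map $\Sigma^\circ\to\Hom(\Gamma,\bbC^\times)$, which is proper because $|h|\to\infty$ at both ends.
It is therefore a finite branched covering of the normalization of its image.
Choose $x$ close to $o$ such that $\overline{b(x)}\in T$ is close to a fixed nonzero point.
A point with the same multiplier has large $|h|$, so it lies near one of the ends.
It is not near $\lambda=\infty$, where $\bar b\in T$ tends to $0$.
Near $o$ the map $a$ is a coordinate.
Hence the covering has degree one, and the multiplier is injective outside a discrete set.
On $\partial X_u$ the multiplier is determined by $a$.
\end{proof}

\section{The Isoperiodic Flow through the Constant Solution}
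\label{sec:flow}

For $u=0$ the map $a$ sends the half curve onto the disc of radius $\sqrt t$, which overlaps itself in $T$ once $t$ is large enough.
In this section we continue the family of embedded discs in another way, by letting the boundary merge where it meets itself.
The main result is Theorem~\ref{thm:hyperelliptic}, which shows that the resulting curves are still hyperelliptic.
We use $a$ as the coordinate on $T$.
Let $G$ be the Green function, with $\ddc G=m-\delta_0$ and $\min G=0$.

\begin{definition}
For $0<t\le1$ let $v_t$ be the smallest function $v\ge0$ on $T$ such that $v-|a|^2$ is locally superharmonic and $\ddc v\le m-t\delta_0$.
The \emph{droplet} $\Omega_t$ is the interior of the closure of $\{v_t>0\}$.
We put
\[
c(t)=\lim_{a\to0}\bigl(v_t(a)+t\log|a|^2\bigr),
\qquad
f(t)=2\bigl(t\log t-t-c(t)\bigr).
\]
\end{definition}

This is the weak formulation of Hele-Shaw flow with a source at $0$; see~\cite{GR18} for closed surfaces.
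We have $v_1=G$ and $\Omega_1=T$.
In general $v_t-tG$ solves an obstacle problem.
By the standard theory~\cite{PSU12} it is of class $C^{1,1}$, the boundary of $\{v_t>0\}$ is a null set, and
\begin{equation}
\label{eq:obstacle}
\ddc v_t=1_{\{v_t>0\}}\,m-t\delta_0 .
\end{equation}
For $t<1$, no other nonnegative function of this regularity solves~\eqref{eq:obstacle}.
The function $h=\partial v_t/\partial a$ is continuous on $T\setminus\{0\}$ and vanishes outside $\Omega_t$.
In $\Omega_t$ we have locally
\begin{equation}
\label{eq:h}
h=\bar a+b(a),
\end{equation}
where $b$ is holomorphic apart from a pole $-t/a$ at $0$.
This is the structure that we found on half curves.
The periods of $(\dd a,\dd b)$ lie in the fixed lattice $\{(\gamma,-\bar\gamma)\mid\gamma\in\Gamma\}$.
So as long as the topology of the droplet does not change, the family is isoperiodic with fixed conformal type, as in~\cite[Section~2]{HOS26}.

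\begin{lemma}
\label{lem:droplet}
The droplets have the following properties.
\begin{enumerate}
\item The sets $\{v_t>0\}$ and $\Omega_t$ are connected and invariant under $a\mapsto-a$, and $m(\Omega_t)=t$.
\item The functions $v_t$ increase with $t$, and $v_t-tG\to0$ uniformly as $t\to1$. The function $f$ is continuous on $(0,1]$.
\item For almost every $t\in(0,1)$, the boundary of $\Omega_t$ consists of finitely many disjoint analytic Jordan curves, and $b$ extends holomorphically across them.
\end{enumerate}
\end{lemma}
\begin{proof}
On a component of $\{v_t>0\}$ not containing $0$, the function $v_t$ would be subharmonic with boundary values zero, which is impossible.
The symmetry follows from the definition, and the area from~\eqref{eq:obstacle}.

By minimality, $v_t\le(t/s)v_s$ for $t\le s$, and $v_t$ is convex in $t$.
Hence $c$ is convex, and so continuous on $(0,1)$.
The Laplacians of $v_t-tG$ are uniformly bounded, so this function is also jointly continuous for $0<t<1$.
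As $t\to1$ these Laplacians tend to zero in $L^2$.
Together with $\min v_t=\min G=0$, this gives $v_t-tG\to0$ uniformly, and proves~(ii).

For (iii) we use the generic regularity theorem of Figalli, Ros-Oton and Serra~\cite[Theorem~1.1]{FRS20}, which in the plane goes back to Monneau~\cite{Mon03}.
It concerns a continuous increasing family of nonnegative solutions of $\Delta v=4\cdot1_{\{v>0\}}$ on a closed disc.
Suppose that for each $t$, the quotients $(v_s-v_t)/(s-t)$ with $s>t$ have a positive lower bound on each compact subset of the boundary circle where $v_t>0$.
Then for almost every $t$ the free boundary has no singular points.
The hypothesis holds on discs in $T\setminus\{0\}$, since $v_s-v_t\ge(s-t)v_t/t$.
At regular points the free boundary is analytic~\cite{KN77}, and $b$ extends by reflection because $b=-\bar a$ there.
\end{proof}

We call the values of $t$ in (iii) \emph{regular}.
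Recall that $T/\pm$ is a sphere.

\begin{theorem}
\label{thm:hyperelliptic}
If $t$ is regular, then $\Omega_t/\pm$ is simply connected.
\end{theorem}
\begin{proof}
Write $\Omega=\Omega_t$ and $Y=T\setminus\Omega$.
We must show that $Y/\pm$ is connected.
Each component of $Y$ is a compact subsurface with connected complement, so it is a disc, an annulus, or a torus with one hole.
In the last case $\Omega$ lifts injectively to $\bbC$.
Then $ab$ is holomorphic on $\Omega$ and equals $-|a|^2$ on the boundary, so it is constant and $\Omega$ is a round disc.
We may therefore assume that all components of $Y$ are discs or annuli.
In particular $\Omega$ is not a disc.

The \emph{Schwarz reflection} is the map
\[
S:\overline\Omega\setminus\{0\}\to T,\qquad S(a)=a-\overline{h(a)}=-\overline{b(a)}.
\]
It is odd and antiholomorphic, and it fixes $\partial\Omega$ pointwise.
Its critical points are the zeros of $b'$.
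This is an even meromorphic function on $\Omega$ with one double pole, and on $\partial\Omega$ it equals $-\bar\tau^2$, where $\tau$ is the unit tangent.
By the argument principle and the Gauss--Bonnet theorem, the number of critical points with multiplicity is
\begin{equation}
\label{eq:count}
2-2\chi(\Omega)=2+2\chi(Y).
\end{equation}
Near $0$, the map $S$ lifts to a homeomorphism onto a punctured neighborhood of $\infty$ in $\bbC$.
Consequently a path of finite length in $T\setminus\partial\Omega$ that avoids the critical values can be lifted through $S$, starting from any preimage of its initial point.

For a component $H$ of $Y$, let $\nu(H)$ be the number of critical points, with multiplicity, whose orbit under $S$ enters $H$.
An orbit enters at most one component.
We claim that
\begin{equation}
\label{eq:claim}
\nu(H)\ge2\chi(H)+1 .
\end{equation}
Suppose instead that $\nu(H)\le2\chi(H)$.
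Let $C_0$ be a boundary circle of $H$, and let $A_1$ be the component of $S^{-1}(\operatorname{int}H)$ that contains a collar of $C_0$ in $\Omega$.
Note that $A_1\cup H\neq T$, since this set omits $0$.

If $H$ is a disc, then its lifts to $\bbC$ are bounded.
So $A_1$ stays away from $0$, and $S:A_1\to\operatorname{int}H$ is proper, of some degree $d$.
The surface $A_1$ has an end besides $C_0$, because $A_1\cup H\neq T$.
Thus $d\ge2$ and $\chi(A_1)\le0$.
It contains $d-\chi(A_1)$ critical points, so $\nu(H)\le2$ forces $d=2$ and $\chi(A_1)=0$.
If $H$ is an annulus, then $\nu(H)=0$, so $S:A_1\to\operatorname{int}H$ is a covering.
It is injective on the collar of $C_0$, and hence bijective.

In both cases $A_1$ is an annulus, each of its ends is mapped with degree one, and no critical point outside $A_1$ has an orbit that enters $H$.
The second end of $A_1$ is therefore bounded by a curve $C_1$ that $S$ maps diffeomorphically onto a boundary circle $C_0'$ of $H$.
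This curve lies in $\Omega\setminus\{0\}$, for otherwise it would be the second boundary circle of $H$ and $A_1\cup H$ would be all of $T$.

We continue inductively, for all boundary circles of $H$ at once.
A prime marks the objects that belong to $C_0'$.
Suppose that $A_j$ lies between $C_{j-1}$ and $C_j$, and that $S$ maps $C_j$ diffeomorphically onto $C_{j-1}'$, taking the side opposite to $A_j$ into $A_j'$.
This holds for $j=1$.
The closure of $A_j'$ contains no critical values.
It therefore lifts to a closed annulus with $C_j$ as one boundary circle.
We call its interior $A_{j+1}$ and its other boundary circle $C_{j+1}$, and the hypothesis holds for $j+1$.

The annuli $A_j$ are pairwise disjoint, because the points of $A_j$ reach $\operatorname{int}H$ after exactly $j$ steps.
Each has the modulus of $A_1$ or of $A_1'$.
Their core curves are homotopic in $\overline\Omega$ to $C_0$, which is not contractible there, so their lengths have a positive lower bound.
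By the length--area inequality, the areas of the $A_j$ have a positive lower bound as well.
This is impossible, and~\eqref{eq:claim} follows.

By~\eqref{eq:count}, the positive integers $\nu(H)-2\chi(H)$ have sum at most $2$.
If $H=-H$, then $\nu(H)$ is even, because the zeros of the even function $b'$ either come in pairs or have even order.
Hence $Y$ is connected or has exactly two components $H$ and $-H$.
\end{proof}

\section{Minimizers of the Free Energy}
\label{sec:minimizers}

We first express the free energy of a critical point in terms of its half curve.
This will give the lower bound $f(t)$.
We then use Theorem~\ref{thm:hyperelliptic} to construct critical points that attain the bound.

\begin{lemma}
\label{lem:trace}
Let $u$ be a critical point of $F_t$.
There is a smooth real function $V$ on $X_u\setminus\{o\}$ with $V=0$ on $\partial X_u$, such that
\[
\dd V=2\Real(h\,\dd a),
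\qquad
\lim_{x\to o}\bigl(V+t\log|a|^2\bigr)=t\log t-t-\tfrac12F_t(u).
\]
\end{lemma}
\begin{proof}
Put $P=L+N^\ast=(\bar\zeta-\zeta^{-1})B^\ast$.
With $\eta$ the Bloch solution at a point of $X_u\setminus\{o\}$, define
\[
M=\Bigl\langle\frac{|(P-h)\eta|^2}{|\eta|^2}\Bigr\rangle,
\qquad
V=t\bigl(|\lambda|-1-\log|\lambda|\bigr)-\tfrac12M .
\]
These functions do not depend on the sign of $\zeta$, and they vanish on the boundary.

Let a dot denote the derivative along a short path in $X_u\setminus\{o\}$.
Since $\av{\tr B^\ast B}=2t$,
\begin{equation}
\label{eq:pairing}
2\Real\av{\tr(P\dot N)}=2t\,\bigl(|\lambda|-\log|\lambda|\bigr)^{\textstyle\cdot}.
\end{equation}
The left side is invariant under gauge transformations $U:T\to\mathrm{SU}(2)$ that vary along the path.
Indeed, $P$ and $\dot N$ are conjugated, and $\dot N$ acquires the additional term $[N,W]-\dbar W$, where $W=U^{-1}\dot U$ is skew-Hermitian.
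This term contributes $\av{\tr((\dbar P+[P,N])W)}$, which is imaginary, because by the compatibility condition
\[
\dbar P+[P,N]=\partial N+(\partial N)^\ast+[N^\ast,N]
\]
is Hermitian.

We choose the gauge in which $\eta=(e^{a\bar z+bz+\varphi},0)$ with $\varphi$ real and periodic.
Then for some function $q$,
\[
N=\begin{pmatrix}a+\dbar\varphi&q\\0&-a-\dbar\varphi\end{pmatrix},
\qquad
P=\begin{pmatrix}h+2\partial\varphi&\ast\\ \bar q&-h-2\partial\varphi\end{pmatrix}.
\]
Hence $M=\av{4|\partial\varphi|^2+|q|^2}$ and $2\Real\av{\tr(P\dot N)}=4\Real(h\dot a)+\dot M$.
Comparing with~\eqref{eq:pairing} gives the formula for $\dd V$.

Near $o$ we use Lemma~\ref{lem:asymptotics}.
In terms of $p$, and by~\eqref{eq:p}, the vector $(P-h)\eta$ corresponds to
\[
-\varepsilon\zeta^{-1}(p_1,p_0)-bp+O(\zeta)
=\partial p-(\partial u)(p_0,-p_1)+O(\zeta)
=-(\partial u)(1,-1)+O(\zeta).
\]
Thus $M\to\av{|\partial u|^2}$.
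Moreover $|a|^2/|\lambda|\to tZ$, and $F_t(u)=\av{|\partial u|^2}-2t\log Z$.
This gives the limit.
\end{proof}

\begin{lemma}
\label{lem:comparison}
Let $u$ be a critical point of $F_t$ with $0<t\le1$.
Then $F_t(u)\ge f(t)$, with equality if and only if $V=v_t\circ a$.
In that case $t<1$, and $a$ maps the interior of $X_u$ biholomorphically onto $\Omega_t$.
\end{lemma}
\begin{proof}
Locally on $X_u\setminus\{o\}$ the function $V-|a|^2=2\Real\int b\,\dd a$ is harmonic.
Hence $\Phi=v_t\circ a-V$ is superharmonic.
By Lemma~\ref{lem:trace} it tends to $\frac12(F_t(u)-f(t))$ at $o$, so it is superharmonic there too.
It is lower semicontinuous on $X_u$ and nonnegative on the boundary.
The strong minimum principle proves the first statement.

Suppose that $\Phi=0$, and let $D$ be the image of the interior of $X_u$.
Since $V$ is finite away from $o$, the only preimage of $0$ is $o$, and it is simple.
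The connected set $\{v_t>0\}$ does not meet $a(\partial X_u)$, so each of its points has exactly one preimage.
On $D\setminus\{0\}$ we have $\ddc v_t=m$, so $D\setminus\{v_t>0\}$ is a null set by~\eqref{eq:obstacle}.
As $a$ is an open map, it is injective on the interior, and
\[
D\subset\Omega_t\subset a(X_u).
\]
By Lemma~\ref{lem:boundary}, all but finitely many $x\in\partial X_u$ are regular points of $a$ and are the only preimage of $a(x)$ in $X_u$.
For these $x$, the point $a(x)$ is not interior to $a(X_u)$, so it is not in $\Omega_t$.
By continuity $a(\partial X_u)$ does not meet $\Omega_t$.
Therefore $D=\Omega_t\neq T$, and $t<1$.
\end{proof}

Call $t\in(0,1)$ \emph{admissible} if $\Omega_t/\pm$ is simply connected and $\Omega_t$ is the interior of a compact Riemann surface with boundary $X$, to which the inclusion $a$ extends holomorphically.
Regular values are admissible by Theorem~\ref{thm:hyperelliptic}.
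For admissible $t$, the Riemann map of $\Omega_t/\pm$ gives a unique even map $\lambda:X\to\overline\bbD$ of degree two with
\begin{equation}
\label{eq:riemann}
\lambda=(a/R)^2+O(a^4),\qquad R>0.
\end{equation}
It is ramified at $0$ and at the points of order two in $\Omega_t$.
Let $g=g(t)$ be the number of the latter.
Then $\chi(X)=1-g$, so $\calT_t=\Hom(\pi_1(\Omega_t),\bbS^1)$ is a torus of dimension $g$.

For $\alpha\in\calT_t$ let $\calH(\alpha)$ be the Hardy space of multivalued holomorphic functions on $\Omega_t$ with monodromy $\alpha$.
Its inner product is
\[
(\phi_1,\phi_2)=\frac1{4\pi}\int_{\partial X}\phi_1\bar\phi_2\,\dd\arg\lambda .
\]
Holomorphic forms on $X$ have arbitrary periods, so $\calH(\alpha)$ contains a function that is holomorphic and nowhere zero on all of $X$.
We fix a sheet over $0$.
Let $k_\alpha\in\calH(\alpha)$ be the unit vector that is orthogonal to the functions vanishing at $0$ and has a positive value $\kappa(\alpha)$ there.
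Thus $\kappa(\alpha)^2$ is the Szeg\H{o} kernel at $(0,0)$ for harmonic measure.

\begin{definition}
\label{def:ualpha}
Let $\beta\in\calT_t$ be the monodromy of $\zeta=\sqrt\lambda=a/R+\dots$, so that $\beta^2=1$.
For $z\in\bbC$ let $E_z=e^{a\bar z-\bar az}$, and let $\rho_z\in\calT_t$ be the monodromy of $E_z^{-1}$.
For $\alpha\in\calT_t$ we define
\[
u_\alpha(z)=\log\frac{\kappa(\alpha\beta\rho_z)}{\kappa(\alpha\rho_z)} .
\]
\end{definition}

If $\gamma\in\Gamma$ then $E_\gamma$ is single-valued on $T$, so $u_\alpha$ is $\Gamma$-periodic.

\begin{lemma}
\label{lem:construction}
Let $t$ be admissible.
Each $u_\alpha$ is a normalized critical point of $F_t$ with $F_t(u_\alpha)=f(t)$, and the map $\alpha\mapsto u_\alpha$ is injective.
\end{lemma}
\begin{proof}
For $j\in\bbZ$ put
\[
\calH_j=\zeta^jE_z\,\calH(\alpha\beta^j\rho_z),
\qquad
e_j=\zeta^jE_z\,k_{\alpha\beta^j\rho_z},
\qquad
\kappa_j=\kappa(\alpha\beta^j\rho_z).
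\]
The space $\calH_j$ consists of the solutions of $(\partial/\partial\bar a+z)\phi=0$ of Hardy class that have monodromy $\alpha$ and order at least $j$ at $0$.
The function $e_j$ is the unit vector in $\calH_j$ that is orthogonal to $\calH_{j+1}$ and has leading term $\kappa_j\zeta^j$.
Since the intersection of all $\calH_j$ is zero, $e_j,e_{j+1},\dots$ is an orthonormal basis of $\calH_j$.
Also $e_{j+2}=\lambda e_j$.

The $e_j$ depend smoothly on $z$.
To see this, choose holomorphic forms $\theta_z$ on $X$, real-linear in $z$, with the same periods as $z\,\dd\bar a-\bar z\,\dd a$.
Multiplication by $\exp\int\theta_z$ identifies $\calH(\alpha\beta^j)$ with $\calH(\alpha\beta^j\rho_z)$, and the inner products become a smooth family on a fixed space.

As before, $\partial$ and $\dbar$ act on $z$.
By~\eqref{eq:h}, both $\dbar$ and $\partial+h$ commute with $\partial/\partial\bar a+z$.
Put $\varepsilon=t/R$, so that $h=-\varepsilon\zeta^{-1}+O(1)$.
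Then $\dbar e_j$ lies in $\calH_j$ and has leading term $(\dbar\kappa_j)\zeta^j$, while $(\partial+h)e_j$ lies in $\calH_{j-1}$ and has leading term $-\varepsilon\kappa_j\zeta^{j-1}$.
Since $h=0$ on $\partial X$, differentiating the orthonormality relations gives $(\dbar e_i,e_j)=-(e_i,(\partial+h)e_j)$.
These facts determine all coefficients:
\[
\dbar e_j=(\dbar\log\kappa_j)\,e_j+\varepsilon\frac{\kappa_{j+1}}{\kappa_j}\,e_{j+1},
\qquad
(\partial+h)e_j=-(\partial\log\kappa_j)\,e_j-\varepsilon\frac{\kappa_j}{\kappa_{j-1}}\,e_{j-1}.
\]
Put $u=u_\alpha=\log(\kappa_1/\kappa_0)$ and $w=\frac12\log(\kappa_0\kappa_1)$.
Then $\eta=e^{zh}(e_0,\zeta^{-1}e_1)$ solves~\eqref{eq:lax} with $L-\partial w$ and $N+\dbar w$ in place of $L$ and $N$.
For small $\zeta$ the solutions $\eta(\zeta)$ and $\diag(1,-1)\eta(-\zeta)$ are pointwise independent, so this system is compatible.
The trace of the compatibility condition says that $w$ is harmonic, hence constant.
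Therefore $u$ solves the sinh-Gordon equation with the constant $\varepsilon$.

The solution $\eta$ has multiplier $E_\gamma e^{h\gamma}=e^{a\bar\gamma+b\gamma}$.
Since $b=-\varepsilon\zeta^{-1}+O(1)$, near $0$ it is a multiple of the solution in Lemma~\ref{lem:asymptotics}.
Comparing the expansions of $a$ gives $R=\varepsilon\av{e^{2u}}$, that is, $t=\varepsilon^2\av{e^{2u}}$.
So $u$ is a critical point of $F_t$.
The function $e^{a\bar\gamma_0+b\gamma_0}$ on $X$ is an eigenvalue of the monodromy and separates the two sheets.
It therefore identifies $X$ with $X_u$, preserving $a$ and $h$.
Now $V$ and $v_t\circ a$ have the same differential and the same boundary values, and Lemma~\ref{lem:comparison} gives $F_t(u)=f(t)$.

For injectivity take $z=0$.
The orthonormality of the functions $\lambda^je_0$ and $\lambda^je_1$ is equivalent to the statement that
\begin{equation}
\label{eq:unitary}
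\frac1{\sqrt2}\begin{pmatrix}e_0(x)&e_0(\sigma x)\\e_1(x)&e_1(\sigma x)\end{pmatrix}
\quad\text{is unitary for almost every }x\in\partial X .
\end{equation}
If $u_\alpha=u_{\alpha'}$, then the vectors $(e_0,e_1)$ and $(e_0',e_1')$ span the same eigenline.
Hence $e_j=\phi e_j'$ for a meromorphic function $\phi$ with monodromy $\alpha/\alpha'$, and $|\phi|=1$ on $\partial X$ by~\eqref{eq:unitary}.
It follows that $\phi\,\calH(\alpha')=\calH(\alpha)$, so both $\phi$ and $1/\phi$ are of Hardy class.
By the maximum principle $\phi$ is constant, and $\alpha=\alpha'$.
\end{proof}

\begin{theorem}
\label{thm:minimizers}
On every flat torus of area $\pi$ and for every $0<t\le1$,
\[
\inf F_t=2\bigl(t\log t-t-c(t)\bigr).
\]
For $t=1$ the infimum is not attained.
Every $t<1$ is admissible, and $\alpha\mapsto u_\alpha$ is a bijection from $\calT_t$ onto the set of normalized minimizers of $F_t$.
Their spectral curve is the Schottky double of $\Omega_t$, and its genus $g(t)\le3$ is the number of points of order two in $\Omega_t$.
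\end{theorem}
\begin{proof}
For $t<1$ minimizers exist, so $\inf F_t\ge f(t)$ by Lemma~\ref{lem:comparison}.
For regular $t$ equality holds by Lemma~\ref{lem:construction}.
The function $t\mapsto\inf F_t$ is concave, hence continuous on $(0,1)$.
It is continuous at $1$ because $F_t(u)$ decreases to $F_1(u)$.
By Lemma~\ref{lem:droplet}, equality holds for all $t\le1$.
Lemma~\ref{lem:comparison} now shows that $F_1$ has no minimizer.

Let $u$ be a normalized minimizer for some $t<1$.
By the same lemma, $a$ identifies the interior of $X=X_u$ with $\Omega_t$, and the two functions $h$ agree.
Since $\sigma$ corresponds to $a\mapsto-a$, the value $t$ is admissible and $\lambda$ is the function~\eqref{eq:riemann}.
It remains to show that $u$ is one of the $u_\alpha$.

Choose Bloch solutions $\xi(z,x)$ such that $\xi(0,\cdot)$ is holomorphic and nowhere zero on $X$.
This is possible because holomorphic line bundles on $X$ are trivial.
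Multiply $\xi$ by the exponential of a holomorphic function with single-valued real part, chosen so that $|\xi|^2=2$ on $\partial X$.
Then $\xi$ has some monodromy $\alpha\in\calT_t$.
Fix $z$, and put $(\tilde e_0,\tilde e_1)=e^{-zh}\xi(z,\cdot)$.
By Lemma~\ref{lem:asymptotics}, these functions lie in the spaces $\calH_0$ and $\calH_1$ of the previous proof.
Their leading terms are $Ce^{-u(z)/2}$ and $Ce^{u(z)/2}\zeta$, and we may assume that $C>0$.
They satisfy~\eqref{eq:unitary}, because the two eigenlines of a unitary monodromy are orthogonal.

Consider the determinant of $\xi(z,x)$ and $\xi(z,\sigma x)$ for $x$ in the interior.
If $x\ne\sigma x$, then $a(x)\neq a(\sigma x)$, so the multipliers differ and the determinant is not zero.
At $o$ it has a simple zero.
At any other ramification point, the derivative of $\xi$ in a local coordinate solves the same linear system as $\xi$, since $\dd\lambda=0$.
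If the zero were not simple, this derivative would be a constant multiple of $\xi$.
The multiplier would then be stationary, contrary to $\dd a\neq0$.

Cramer's rule therefore writes every element of $\calH_0$ as $Q_0(\lambda)\tilde e_0+Q_1(\lambda)\tilde e_1$, with $Q_0,Q_1$ in the Hardy space of the disc.
The element lies in $\calH_1$ exactly when $Q_0(0)=0$, and in $\calH_2$ exactly when also $Q_1(0)=0$.
By~\eqref{eq:unitary}, $\tilde e_j$ is a unit vector orthogonal to $\calH_{j+1}$ for $j=0,1$.
Thus $\tilde e_j=e_j$, and the leading terms give $e^{u(z)}=\kappa_1/\kappa_0$.
\end{proof}

\section{Phases and Periods Modulo Two}
\label{sec:phases}

Theorem~\ref{thm:minimizers} does not yet say which minimizers are translates of one another.
Translation by $z$ acts on $\calT_t$ as multiplication by $\rho_z$, and we compute this action on cycles tied to the branch points, as in~\cite[Section~3]{HOS26}.

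Let $\omega_1,\dots,\omega_g$ be the points of order two in $\Omega_t$.
Join $0$ to the points $\lambda(\omega_j)$ by simple arcs in the disc that meet only at $0$.
Their preimages are loops that form a basis of $H_1(\Omega_t,\bbZ)$.
Let $\varpi_j\in\Gamma$ be the period of $\dd a$ on the $j$-th loop.
Since $\dd a$ is odd, $\varpi_j/2$ represents $\omega_j$.
Hence the classes of the $\varpi_j$ in $\Gamma/2\Gamma$ are nonzero and distinct.
For $g=2$ and $g=3$ this says that the triple of~\cite{HOS26} is $(1,1,0)$ and $(1,1,1)$, respectively.
In particular any two of the $\varpi_j$ are linearly independent over $\bbR$.
In this basis
\begin{equation}
\label{eq:rho}
\rho_z=\bigl(e^{z\bar\varpi_j-\bar z\varpi_j}\bigr)_{j=1,\dots,g},
\end{equation}
so the orbits of the translations are tori of dimension $\min(g,2)$.

Let $\gamma_1$ be a shortest nonzero vector of $\Gamma$, and put $t_1=|\gamma_1|^2/4$.
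Then $t_1\le\pi/\sqrt{12}<1$, with equality for the hexagonal lattice.

\begin{theorem}
\label{thm:phases}
The function $g$ is nondecreasing on $(0,1)$, and it vanishes exactly for $t\le t_1$.
The normalized minimizers of $F_t$ are as follows.
\begin{enumerate}
\item If $g=0$, the only minimizer is $u=0$.
\item If $g=1$, the minimizer is unique up to translation, and its group of periods is $\Gamma+\bbR\gamma_1$.
\item If $g=2$, the minimizer is unique up to translation, and its group of periods is discrete.
\item If $g=3$, the minimizers form a three-dimensional torus, and their classes modulo translation form a circle.
\end{enumerate}
A minimum point of $G$ lies in no $\Omega_t$ with $t<1$.
Case~(iv) occurs for some $t$ if and only if no point of order two is a minimum point of $G$.
\end{theorem}
\begin{proof}
The droplets increase with $t$, so $g$ is nondecreasing.
For $t\le t_1$ the solution of~\eqref{eq:obstacle} is $|a|^2-t-t\log(|a|^2/t)$ on the disc $|a|^2<t$ and zero elsewhere, so $g=0$.
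For $t>t_1$ the function $v_t-v_{t_1}$ is positive and superharmonic on the disc $\Omega_{t_1}$.
If $v_t$ vanished at a boundary point of this disc, then so would its gradient, contrary to Hopf's lemma.
Hence $\Omega_t$ contains the closed disc, and in particular the point $\gamma_1/2$.

The four cases follow from Theorem~\ref{thm:minimizers} and~\eqref{eq:rho}.
In case~(ii), the segment from $-\gamma_1/2$ to $\gamma_1/2$ is a loop in $\Omega_t$ with primitive period.
So $\varpi_1=\pm\gamma_1$, and $\rho_z$ is trivial exactly when $\Imag(z\bar\gamma_1)\in\pi\bbZ$.

For $t<1$ the function $G-v_t$ is nonnegative and superharmonic on $\Omega_t$, with a pole at $0$.
Thus $G>0$ on $\Omega_t$.
Conversely, by Lemma~\ref{lem:droplet}(ii), a point with $G>0$ lies in $\Omega_t$ for $t$ close to $1$.
\end{proof}

The cases $t=t_1$ and $t=1$ give two sharp inequalities.
Let $\mu_1=4|\gamma_1|^2$ be the first positive eigenvalue of $-\Delta$.
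Then every $w\in H^1(T)$ satisfies
\begin{align*}
\log\av{e^w}+\log\av{e^{-w}}&\le\mu_1^{-1}\av{|\nabla w|^2},\\
\log\av{e^w}+\log\av{e^{-w}}&<\frac1{16\pi}\int_T|\nabla w|^2\,\dd x\,\dd y+2+2c(1).
\end{align*}
In the first, the factor $\mu_1^{-1}$ is optimal and equality holds only for constants.
The second is the inequality of Ohtsuka and Suzuki with its optimal additive constant.

We now return to the problem of Joyce and Montgomery.
Each minimizer $u$ of $F_t$ defines a state $n_\pm=e^{\pm2u}/Z$, with stream function $u/t$.
Since $Z=R^2/t$ with $R$ as in~\eqref{eq:riemann}, the energy of this state depends only on $t$.
It is
\[
\calE_t=t^{-2}\bigl(f(t)+2t\log(R^2/t)\bigr).
\]

\begin{theorem}
\label{thm:entropy}
The map $t\mapsto\calE_t$ is an increasing homeomorphism from $[t_1,1)$ onto $[0,\infty)$.
The maximum entropy states of energy $\calE_t$ are exactly
\[
n_\pm=\frac{e^{\pm2u_\alpha}}{\av{e^{2u_\alpha}}},\qquad\alpha\in\calT_t .
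\]
The maximal entropy is a strictly concave $C^1$ function of the energy, with derivative $-t$ at $\calE_t$.
\end{theorem}
\begin{proof}
Let $n$ be any state, with stream function $\psi$.
Jensen's inequality gives
\[
\av{n_\pm\log n_\pm}\ge\pm2t\av{\psi n_\pm}-\log\av{e^{\pm2t\psi}},
\]
with equality exactly when $n_\pm$ is proportional to $e^{\pm2t\psi}$.
Adding the two inequalities, we obtain
\begin{equation}
\label{eq:duality}
\calS(n)+t\,\calE(n)\le-\frac{F_t(t\psi)}t\le-\frac{f(t)}t .
\end{equation}
Equality holds throughout if and only if $n$ is the state of a minimizer of $F_t$.
This identifies the maximum entropy states of energy $\calE_t$.

The compactness of minimizers noted in Section~\ref{sec:problem} shows that $\calE_t$ is continuous.
It vanishes at $t_1$ and is positive for $t>t_1$.
If $\calE_t=\calE_s>0$, then one and the same state has $n_+$ proportional to $e^{2t\psi}$ and to $e^{2s\psi}$, so $t=s$.
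If $\calE_t$ were bounded along a sequence $t\to1$, then a subsequence of minimizers would converge weakly to a minimizer of $F_1$.
There is none, so $\calE_t\to\infty$.
This proves the first statement.

By~\eqref{eq:duality} the maximal entropy is a minimum of affine functions of the energy, and the one of slope $-t$ attains the minimum at $\calE_t$.
This slope is continuous and strictly decreasing in the energy, which proves the last statement.
\end{proof}

For rectangular tori we can make the transition explicit.
We write $\mathbf K$ and $\mathbf E$ for the complete elliptic integrals of modulus $k\in[0,1)$, and $k'=\sqrt{1-k^2}$.
By Landen's transformation, $(1+k')\mathbf K$ increases from $\pi$ to $\infty$.

\begin{theorem}
\label{thm:rectangle}
Let $\Gamma=\ell_1\bbZ+i\ell_2\bbZ$ with $\ell_1\le\ell_2$ and $\ell_1\ell_2=\pi$.
Define $k$ by $(1+k')\mathbf K=\pi\ell_2/\ell_1$, and put
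\[
t_2=\frac{\mathbf E}{1+k'},
\qquad
\calE_\ast=\frac{\ell_2^2}{\mathbf E^2}\Bigl(1+k'^2-\frac{2\mathbf E}{\mathbf K}\Bigr).
\]
Then $\calE_{t_2}=\calE_\ast$, and at each energy $\calE$ the maximum entropy state is unique up to translation.
For $0<\calE\le\calE_\ast$ it is a bar: it depends only on $y=\Imag z$.
For $\calE>\calE_\ast$ it is a dipole: after a translation, $u$ is even in $x$ and in $y$, strictly decreasing in $x\in(0,\ell_1/2)$ and in $y\in(0,\ell_2/2)$, and
\[
u\bigl(z+\tfrac12(\ell_1+i\ell_2)\bigr)=-u(z).
\]
\end{theorem}
\begin{proof}
The heat kernel of $T$ is a product of heat kernels of circles, so at all times it is smallest at $\frac12(\ell_1+i\ell_2)$.
The same is then true of $G$.
By Theorem~\ref{thm:phases} we have $g\le2$, and the minimizers are unique up to translation.

Let $t_\ast=\sup\{t\mid g(t)\le1\}$.
For $t\ge t_1$ with $g(t)\le1$, the minimizer is zero or is a function of $y$ with least period $\ell_2$.
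Integrating~\eqref{eq:sinh} gives, after a translation and for some modulus $k$,
\begin{equation}
\label{eq:bar}
e^{2u}=\frac{\dn^2(sy,k)}{k'},\qquad s=\frac{2\mathbf K}{\ell_2},\qquad 4\varepsilon^2=s^2k'.
\end{equation}
We have $(\dn'/\dn)^2=1+k'^2-\dn^2-k'^2/\dn^2$, and both $\dn^2$ and $k'^2/\dn^2$ have mean $\mathbf E/\mathbf K$.
Hence
\begin{equation}
\label{eq:bar energy}
t=\frac{\mathbf K\mathbf E}{\ell_2^2},
\qquad
\calE_t=\frac{\ell_2^2}{\mathbf E^2}\Bigl(1+k'^2-\frac{2\mathbf E}{\mathbf K}\Bigr).
\end{equation}
These energies are bounded, so $t_\ast<1$.
By compactness some minimizer at $t_\ast$ has the form~\eqref{eq:bar}, so $g(t_\ast)\le1$.

Consider variations of this minimizer whose mean in $x$ vanishes for every $y$.
On these, the second variation of $F_{t_\ast}$ is a positive multiple of the quadratic form of
\[
-\Delta-8\varepsilon^2\bigl(e^{2u}+e^{-2u}\bigr)=-\Delta-2s^2\bigl(\dn^2+k'^2/\dn^2\bigr).
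\]
The positive function $\dn+k'/\dn$ is an eigenfunction of this operator with eigenvalue $-s^2(1+k')^2$.
So the least eigenvalue on our variations is
\[
(2\pi/\ell_1)^2-s^2(1+k')^2 ,
\]
and it is nonnegative by minimality.
On the other hand, for $t>t_\ast$ the $x$-derivative of a minimizer is a nonzero solution of the linearization of~\eqref{eq:sinh}, and its mean in $x$ vanishes.
After normalization in $L^2$, these derivatives have a nonzero limit along a sequence $t\to t_\ast$.
Therefore the least eigenvalue is zero, which means that $(1+k')\mathbf K=\pi\ell_2/\ell_1=\ell_2^2$.
Now~\eqref{eq:bar energy} gives $t_\ast=t_2$ and $\calE_{t_2}=\calE_\ast$.

Finally let $t>t_2$.
Steiner symmetrization on the circles, first in $x$ and then in $y$, preserves the distribution of a function and does not increase its Dirichlet integral~\cite{Kaw85}.
So some minimizer is even and nonincreasing in $|x|$ and $|y|$ on the centered rectangle.
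Its partial derivatives solve the linearized equation and do not vanish identically, since $g=2$.
By the strong maximum principle the monotonicity is strict.
The function $-u$ is also a minimizer, hence a translate of $u$, and the translation takes the maximum point to the minimum point.
\end{proof}

\begin{example}
On the square torus we have $k=0$, $t_1=t_2=\pi/4$ and $\calE_\ast=0$.
At every positive energy the maximum entropy state is a dipole, unique up to translation.
On the hexagonal torus the disc reaches all three points of order two at $t_1=\pi/\sqrt{12}$.
So $g=3$ at every positive energy, and modulo translations the maximum entropy states form a circle.
\end{example}

\end{document}
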